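\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\Fcal{\mathcal{F}}
\def\Gcal{\mathcal{G}}
\def\Ncal{\mathcal{N}}
\def\Bcal{\mathcal{B}}
\def\Ecal{\mathcal{E}}
\def\mfr{\mathfrak{m}}
\def\hh{\widehat{h}}
\def\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Leb}{Leb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Special hypersurfaces of polarized endomorphisms}
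\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polarized endomorphism of a complex projective variety of any dimension. Call an irreducible hypersurface $Y$ special if it is preperiodic, or if, up to iteration and a finite cover, it is pulled back from a torsion coset by a semiconjugacy onto an abelian variety. We prove that the following are equivalent.
\begin{enumerate}
\item $Y$ is special.
\item The preperiodic points of $f$ are Zariski dense in $Y$.
\item (For $f$ and $Y$ defined over $\Qbar$.) The canonical height of $Y$ is zero.
\end{enumerate}
This solves the dynamical Manin--Mumford and Bogomolov problems in codimension one. For regular polynomial skew products of $\C^k$, it implies both conjectures for subvarieties of every dimension.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Special maps and preperiodic points}
A rational map of $\PP^1$ is \emph{special} if it is conjugate to a power map, a $\pm$Chebyshev map or a Latt\`es map. These maps come from algebraic groups, and they are the exceptions in most rigidity theorems. We will use the following one.

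\begin{thm}[Zdunik \cite{Zdu}]\label{thm:Zdunik}
Let $g$ be a non-special rational map of degree at least $2$, and let $\alpha$ be the dimension of its measure of maximal entropy. Then this measure is singular with respect to the $\alpha$-dimensional Hausdorff measure.
\end{thm}

Y.~Zhang \cite{YZha} recently defined special regular polynomial skew products of $\C^2$. He showed that an arithmetic condition on the periodic points, namely that all multipliers lie in one number field, forces a skew product to come from a group. The central open problem of this kind in higher dimension concerns the position of the preperiodic points.

An endomorphism $f$ of a projective variety $X$ is \emph{polarized of degree $d\ge2$} if $f^*L\simeq L^{\otimes d}$ for an ample line bundle $L$. Every non-invertible surjective endomorphism of $\PP^k$ is polarized. An irreducible subvariety $Y$ is \emph{preperiodic} if there are only finitely many distinct $f^n(Y)$. Over $\Qbar$ it has a canonical height $\hh(Y)\ge0$. This height vanishes exactly when, for every $\eps>0$, the points of canonical height less than $\eps$ are Zariski dense in $Y$ \cite[Theorem 1.10]{Zha95b}.

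S.-W.~Zhang \cite{Zha95b,Zha06} conjectured that $Y$ is preperiodic if it contains a Zariski dense set of preperiodic points (\emph{dynamical Manin--Mumford}), or if $\hh(Y)=0$ (\emph{dynamical Bogomolov}). For multiplication by $2$ on abelian varieties and tori, these are theorems of Raynaud \cite{Ray}, Laurent \cite{Lau}, Ullmo \cite{Ull} and S.-W.~Zhang \cite{Zha95a,Zha98}. Ghioca, Tucker and Zhang \cite{GTZ} found exceptions. If $E$ is an elliptic curve with complex multiplication, $|a|=|b|>1$ and $a/b$ is not a root of unity, then the diagonal of $E\times E$ is not preperiodic under $([a],[b])$. Since then the problem has been to determine all the exceptions.

Ghioca, Nguyen and Ye \cite{GNY1,GNY2} solved it for split endomorphisms of $(\PP^1)^k$; see also Mavraki--Schmidt--Wilms \cite{MSW}. Their proof uses the coordinate projections to compare one-variable Julia sets. Dujardin, Favre and Ruggiero \cite{DFR} treated regular polynomial endomorphisms of $\C^2$, for curves having a point at infinity that is not eventually superattracting. Fakhruddin \cite{Fak14} treated very general endomorphisms of $\PP^k$. See Gauthier--Taflin \cite{GT} for sparsity and uniformity results in families, and Gauthier--Zhang \cite{GZ} for the analogous problem for H\'enon maps.

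\subsection{Special hypersurfaces}
The example on $E\times E$ propagates to any system that is semiconjugate to it, and to finite quotients of such a system. This leads to the following definitions.

\begin{defi}
A \emph{cover} of $(X,f)$ is a finite surjective morphism $p:X'\to X$, with $X'$ normal and irreducible, together with an endomorphism $f'$ of $X'$ that is injective on the general fiber of $p$ and satisfies $p\circ f'=f^m\circ p$ for some $m\ge1$.

A \emph{factor} of $(X',f')$ is a dominant rational map $\pi:X'\dashrightarrow Z$ with $\pi\circ f'=g\circ\pi$, where $g$ is polarized of the same degree $d^m$ as $f'$. It is \emph{abelian} if $Z$ is an abelian variety and $g$ is an isogeny.
\end{defi}

A \emph{hypersurface} is an irreducible subvariety of codimension one. A \emph{torsion coset} is a translate of a connected algebraic subgroup by a torsion point.

\begin{defi}
A hypersurface $Y\subset X$ is \emph{special} if one of the following holds.
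\begin{enumerate}
\item[($\dagger1$)] $Y$ is preperiodic.
\item[($\dagger2$)] There are a cover $p:X'\to X$, an abelian factor $\pi:X'\dashrightarrow Z$ and a hypersurface $Y'\subset X'$ such that $\overline{\pi(Y')}$ is a torsion coset of codimension one and $p(Y')=f^n(Y)$ for some $n\ge0$.
\end{enumerate}
\end{defi}

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $f$ be a polarized endomorphism of a complex projective variety $X$, and let $Y\subset X$ be a hypersurface. The following assertions are equivalent.
\begin{enumerate}
\item $Y$ is special.
\item The preperiodic points of $f$ are Zariski dense in $Y$.
\end{enumerate}
If $X$, $f$ and $Y$ are defined over $\Qbar$, they are also equivalent to
\begin{enumerate}
\item[(3)] $\hh(Y)=0$.
\end{enumerate}
\end{thm}

There is no assumption on the dimension, on the singularities of $X$, or on the dynamics of $f$. If $Y$ satisfies ($\dagger2$) but not ($\dagger1$), then $\dim Z\ge2$, so two Lyapunov exponents of $f$ take the minimal value $\frac12\log d$. For all other maps, Zhang's two conjectures hold for hypersurfaces in their original form.

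A \emph{regular polynomial skew product} of $\C^k$ is a polynomial map
\[
f(z_1,\dots,z_k)=\bigl(p_1(z_1),\,p_2(z_1,z_2),\,\dots,\,p_k(z_1,\dots,z_k)\bigr)
\]
of degree $d\ge2$ that extends to an endomorphism of $\PP^k$. For these maps we obtain every codimension.

\begin{thm}\label{thm:skew}
Let $f$ be a regular polynomial skew product of $\C^k$, and let $Y\subset\C^k$ be an irreducible subvariety. Then $Y$ is preperiodic if and only if it contains a Zariski dense set of preperiodic points. Over $\Qbar$, this holds if and only if $\hh(\overline Y)=0$.
\end{thm}

For a general polarized endomorphism we do not treat higher codimension, because our argument needs the iterates of $Y$ to intersect each other.

The proof goes as follows. Suppose that $\hh(Y)=0$ and that $Y$ is not preperiodic. The hypersurfaces $f^n(Y)$ then accumulate on a measured family of analytic plaques. Intersections of several $f^n(Y)$ have small height, so they equidistribute. As a result the plaques and their iterates can only cross according to the equilibrium measure (Proposition~\ref{prop:admissible}). The key step, Theorem~\ref{thm:key}, says that such a family yields plaques that do not dominate some factor, which is a curve, a power map or an abelian variety. A second use of equidistribution transfers this property from the plaques to $Y$.

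Several ideas come from earlier work. Plaques are extracted from algebraic cycles as in the theory of laminar and woven currents \cite{BLS,Duj,Din}. The height estimate for intersections is a variant of the logarithmic equidistribution of Chambert-Loir and Thuillier \cite{CLT}. Renormalization along inverse branches is used as in Berteloot--Dupont \cite{BD}, and Lemma~\ref{lem:codim1} is modeled on Favre--Pereira \cite{FP}.

\section{Inverse branches and invariant foliations}
After normalizing, we may assume that $X$ is normal. The case of curves is trivial, so we assume $k=\dim X\ge2$. Replacing $L$ by a power, we embed $X$ in a projective space so that $f$ is induced by a homogeneous polynomial map $F$ of degree $d$ that does not vanish on the punctured cone over $X$. Let $\beta$ be the Fubini--Study form. The letters $A$ and $c$ denote large and small positive constants, which may change from line to line.

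\subsection{Boxes}
The forms $d^{-n}f^{n*}\beta$ have uniformly bounded local potentials. They converge to the Green current $T$, which has continuous local potentials and satisfies $f^*T=dT$. Put $\mu=T^k$ and $J=\supp\mu$. We do not normalize the mass of $\mu$, and on a cover we use $p^*T$. The measure $\mu$ satisfies $f^*\mu=d^k\mu$, gives no mass to pluripolar sets, and integrates the logarithm of the distance to any proper subvariety. It is mixing and its Lyapunov exponents are positive; see \cite{BrD,Gue,DS}, applied on a resolution of $X$.

All \emph{balls} are small coordinate balls in a smooth Zariski open subset of $X$, which we allow ourselves to shrink finitely many times. A \emph{box} consists of a ball $B$ meeting $J$ and a set $\Omega$ of sequences $(h_n)_{n\ge0}$ of inverse branches of $f^n$ on $3B$, with $f\circ h_{n+1}=h_n$ and $\operatorname{diam}h_n(3B)\le Ae^{-cn}$. We embed $B\times\Omega$ in the natural extension of $(X,f,\mu)$ by $(y,(h_n))\mapsto(h_n(y))$, and we require it to have positive measure. Since $\mu$ has constant Jacobian, this measure is a product $\mu\otimes P$, and $P\{h_n=h\}\le d^{-kn}$ for each branch $h$.

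For $\mu$-almost every $x$ there are boxes around $x$ with $P(\Omega)$ arbitrarily close to $1$. By mixing, for every box and every open set $V$ meeting $J$,
\begin{equation}\label{eq:many}
\text{at least $c\,d^{kn}$ branches $h_n$ map $3B$ into $V$, for all large $n$.}
\end{equation}
Here $c$ depends only on $V$ and on a lower bound for $P(\Omega)$.

\begin{lem}\label{lem:normal}
Let $\Gcal$ be an invariant algebraic foliation of codimension $r$, possibly the foliation by points. Let $\lambda$ be the smallest Lyapunov exponent on $TX/\Gcal$. The boxes can be chosen so that each $(h_n)\in\Omega$ comes with a chart $\zeta$ on $2B$, an integer $e$, and a submersion $\xi:2B\to\C^r$ defining $\Gcal$, with the following properties.

Let $\psi_n$ be uniformly bounded holomorphic functions on a ball $U$, and consider only those $n$ for which $h_n(3B)$ lies in a given compact subset of $U$.
\begin{enumerate}
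\item If $|d\psi_n|\ge c$, then $\|\psi_n\circ h_n\|_B\ge e^{-An}$. The sequence $\psi_n\circ h_n/\|\psi_n\circ h_n\|_B$ is relatively compact on $2B$, and its limits are polynomials of degree at most $e$ in $\zeta$.
\item If the $\psi_n$ are first integrals of $\Gcal$, then $\psi_n\circ h_n=a_n\circ\xi+O(e^{-3\lambda n/2})$ with $a_n$ affine.
\item If $t:U\to\C^r$ is a submersion defining $\Gcal$, then $t\circ h_n$ and $\xi$ have the same fibers for large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Away from a proper subvariety $\Sigma$, the sizes and the derivatives of the local inverse branches of $f$ are controlled by powers of $\dist(\cdot,\Sigma)$. The same holds for flow boxes of $\Gcal$ and for the germs induced on its transversals. Since $\log\dist(\cdot,\Sigma)$ is integrable, these bounds are tempered. The normal form theorem for tempered sequences of holomorphic contractions (\cite[Theorem 2]{JV}, \cite{BDM}) then gives, for small $\eps>0$ and almost every backward orbit, a factorization
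\[
h_n=\Theta_n\circ R_n\circ\zeta .
\]
Here $R_n$ is a polynomial automorphism of bounded degree with $|R_n\circ\zeta|\le Ae^{-n(\lambda_0-\eps)}$, where $\lambda_0$ is the smallest exponent. The map $\Theta_n$ is injective and $Ae^{\eps n}$-Lipschitz on the ball of radius $ce^{-\eps n}$.

Replacing $\psi_n\circ\Theta_n$ by its Taylor polynomial of order $M$ changes $\psi_n\circ h_n$ by $O(e^{-n(M+1)(\lambda_0-3\eps)})$. The lower bound in (1) holds because $\|Df\|$ is bounded. Taking $M$ large gives the rest of (1). The same factorization for the transversal germs, with $M=1$, gives (2) and (3).
\end{proof}

\subsection{Peak points}
An analytic set meeting $J$ might a priori carry no mass for $T$. This does not happen at typical points.

\begin{lem}\label{lem:peak}
Every ball $V$ contains an open set $O_V$, with $\mu(V\setminus O_V)=0$, such that $T^j\wedge[W]\ne0$ for every closed analytic subset $W$ of $V$ of pure dimension $j$ that meets $O_V$.
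\end{lem}

\begin{proof}
We use standard pluripotential theory \cite{GuZe}. Identify $V$ with the unit ball, write $T=dd^cG$, and put $\chi=1-|z|^2$. Let $u$ be the largest plurisubharmonic function below $G+\chi$. It is continuous on $\overline V$, it satisfies $u\ge G$ with equality on $\partial V$, and $(dd^cu)^k=0$ on $\{u<G+\chi\}$. Put $O_V=\{u>G\}$. Demailly's inequality gives $(dd^cG)^k\le(dd^cu)^k$ on the contact set $\{u=G\}$, so this set is $\mu$-null.

If $W$ meets $O_V$, then $W\cap\{u-\eps\chi-\eps>G\}$ is nonempty and relatively compact for small $\eps$. By the comparison principle on $W$, its mass for $(dd^cG)^j$ is at least its mass for $(\eps\,dd^c|z|^2)^j$, which is positive.
\end{proof}

Fix a countable basis of balls. A point $x\in J$ is a \emph{peak point} if $x\in O_V$ for every ball $V$ of the basis containing $x$. Almost every point is a peak point.

\subsection{Algebraization}

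\begin{lem}\label{lem:alg}
Let $\Fcal$ be a nonsingular holomorphic foliation on a ball $B$ meeting $J$, and let $m\ge1$. Assume that for every ball $B'\subset B$ meeting $J$ there are only finitely many foliations $h^*\Fcal$, where $h:B'\to B$ is an inverse branch of an iterate of $f^m$. Then $\Fcal$ is the pull-back, by a meromorphic section over $B$, of an invariant algebraic foliation on a cover of $X$. One cover serves for finitely many such $\Fcal$.
\end{lem}

\begin{proof}
Take for $B'$ the ball of a box. By \eqref{eq:many}, there is a foliation $\Fcal'$ on $B'$ such that, for infinitely many $n$, at least $c\,d^{kn}$ branches $h:B'\to\frac12B$ of $f^n$ satisfy $h^*\Fcal=\Fcal'$. Let $v$ be a nowhere vanishing holomorphic multivector field spanning $\Fcal$. Lift $B$ holomorphically to the cone over $X$ by $x\mapsto\tilde x$, and put
\[
\Lambda_n(x)=F^n(\tilde x)\wedge DF^n(\tilde v).
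\]
For $x\in h(B')$ this is the Pl\"ucker vector of the projective tangent space of $\Fcal'$ at $f^n(x)$. Both $|F^n|$ and $|\Lambda_n|$ are at most $e^{Ad^n}$ on $\frac34B$. For a fixed $y\in B'$, both are at least $e^{-Ad^n}$ at $h(y)$ when $n$ is large, since $Dh(y)$ is bounded.

Suppose that the graph of the Pl\"ucker map of $\Fcal'$ has Zariski closure of dimension greater than $k$. By a dimension count, for each large $e$ there is a form $Q$ of bidegree $(e,e)$ whose restriction $q$ to the graph is nonzero and vanishes to order at least $c\,e^{1+1/k}$ at the center of $B'$. Put
\[
u_n=\frac1{e\,d^n}\log\bigl|Q(F^n,\Lambda_n)\bigr| .
\]
Choose $y$ with $q(y)\neq0$. For large $n$ we have $u_n\le A$ on $\frac34B$ and $u_n(h(y))\ge-A$, with $A$ independent of $e$. The Chern--Levine--Nirenberg inequality gives
\[
\int_{\frac12B}dd^cu_n\wedge(d^{-n}f^{n*}\beta)^{k-1}\le A .
\]
By Lelong's lower bound for the volume of $\{q=0\}$, each of the disjoint sets $h(B')$ contributes at least $c\,e^{1/k}d^{-kn}$ to this integral. Hence $e^{1/k}\le A$, which is false for large $e$.

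So the Pl\"ucker coordinates of $\Fcal'$, and therefore those of $\Fcal$, are algebraic functions. The latter generate a finite extension $\mathcal K$ of $\C(X)$. Take a branch $h_0:B'\to B'$ of an iterate of $f^m$. The operator $h_0^*$ is injective on foliations, so some power of $h_0$, which is a branch of an iterate $f^{m'}$, fixes $\Fcal$. Composition with $f^{m'}$ then maps $\mathcal K$ into itself, and its image generates $\mathcal K$ over $\C(X)$. The normalization of $X$ in $\mathcal K$ is the required cover. For several foliations, take the compositum.
\end{proof}

\subsection{Foliations of codimension one}
Let $\widetilde X$ be a resolution of $X$. By \cite[Theorem 1.2]{CMZ}, the Albanese map of $\widetilde X$ is dominant, and the induced endomorphism is polarized of degree $d$. Taking a fixed point as origin, we get an abelian factor. In particular, the eigenvalues of $f^*$ on $H^1(\widetilde X,\C)$ have modulus $\sqrt d$.

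\begin{lem}\label{lem:codim1}
Let $\Fcal$ be an invariant algebraic foliation of codimension one. After replacing $(X,f,d)$ by a cover, $\Fcal$ is defined by one of the following.
\begin{enumerate}
\item[(a)] A factor $\pi:X\dashrightarrow\PP^1$ with irreducible general fiber, for which $g$ is not special.
\item[(b)] A holomorphic $1$-form on $\widetilde X$ that is an eigenvector of $f^*$.
\item[(c)] A form $\sum a_i\,du_i/u_i$, where $a_i\in\C$, $u_i\in\C(X)^*$ and $u_i\circ f=u_i^d$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\omega$ be a rational $1$-form defining $\Fcal$. We will use that $f^*$ multiplies the degree of a Weil divisor by $d$, and that $f_*$ multiplies it by $d^{k-1}$.

\smallskip\noindent
\textbf{Step 1. Unless (a) holds, some $\omega^{\otimes m}/v$, with $v\in\C(X)^*$, is an eigenvector of $f^*$.}
If $\Fcal$ has a rational first integral, Stein factorization gives a factor onto a curve with irreducible general fiber. If the curve is elliptic or $g$ is special, then $g$ preserves a rational pluricanonical form up to a constant, and we pull this form back.

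Otherwise $\Fcal$ has finitely many invariant hypersurfaces \cite{Jou,Ghy}. Let $\Delta$ be their sum. At a general point of a prime divisor $E$, the map $f$ has the form $(x_1^e,x_2,\dots,x_k)$. Hence $E$ is $\Fcal$-invariant if and only if $f(E)$ is. Moreover $f^*\omega$ acquires an extra zero of order $e-1$ along $E$ in that case, and none otherwise. So
\[
\dv(f^*\omega)+\Delta=f^*D,\qquad\text{where } D=\dv(\omega)+\Delta .
\]
As $f^*\omega$ is a rational multiple of $\omega$, we get $f^*D\sim D$, and so $f^n_*D\sim d^{kn}D$. But $f^n_*D$ is a difference of effective divisors of degree $O(d^{(k-1)n})$. Therefore $D$ is numerically trivial on $\widetilde X$ modulo exceptional divisors, and a multiple of its class comes from $\Pic^0(\widetilde X)$. On this group $f^*-1$ is an isogeny. Thus $mD=\dv(v)$ for some $m$ and $v$. The pluriform $\omega^{\otimes m}/v$ and its pull-back have the same divisor, so they are proportional.

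\smallskip\noindent
\textbf{Step 2. We determine the eigenform.}
Adjoining $v^{1/m}$ gives a cover. So we may assume $f^*\omega=a\omega$ with $a\in\C^*$.

The form $\omega$ is closed. Indeed, let $w,w'$ be Oseledets vectors at a typical point of the natural extension, with exponents $\lambda_w,\lambda_{w'}$. By recurrence in both time directions, $\omega(w)\ne0$ implies $\log|a|=\lambda_w$, and $d\omega(w,w')\neq0$ implies $\log|a|=\lambda_w+\lambda_{w'}$. Since $\omega$ divides $d\omega$ and the exponents are positive, $d\omega=0$.

The polar locus of $\omega$ in $X$ is then backward invariant in codimension one. After iterating, $f^*E=dE$ for each polar prime divisor $E$. Near a general point of $E$ write $\omega=du+b\,dx_1/x_1$. Pull-back multiplies the order of the pole of $u$, and the residue $b$, by $d$. So $u$ has no pole, and $a=d$ if such an $E$ exists.

Choose $\widetilde X$ so that the poles of $\omega$ have normal crossings. Locally $\omega=du+\sum b_i\,dx_i/x_i$, and the polar divisors of the functions $u$ glue to an effective exceptional divisor $P$. Their principal parts give a nonzero section of $\mathcal O(P)$ on each component of $P$. If $P\ne0$, some component is covered by curves on which $P$ is negative \cite[Lemma 3.6.2]{BCHM}, a contradiction. So $\omega$ is logarithmic.

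If $\omega$ has no polar divisor in $X$, its residue divisor is exceptional and numerically trivial, hence zero. This is (b). Otherwise $a=d$. Consider the direct limit of the mixed Hodge structures $H^1(U,\Q)$ over the smooth Zariski open sets $U\subset X$. The kernel of $f^*-d$ is a substructure which meets the weight one part $H^1(\widetilde X,\Q)$ trivially. It is therefore of type $(1,1)$, so it is spanned by logarithmic forms with periods in $2\pi i\Z$. These are forms $du/u$ with $u\circ f$ a constant multiple of $u^d$. Rescaling $u$ gives (c).
\end{proof}

\section{Admissible families}
\subsection{Definition}
A \emph{family} on a ball $U$ is a finite positive measure $\nu$ with compact support in the space of holomorphic functions on $U$ without critical points. The zero set $D$ of a function $\psi\in\supp\nu$ is a \emph{plaque}. The family is \emph{finite-dimensional} if its support spans a finite-dimensional vector space. If $h:V\to U$ is an inverse branch of $f^n$ on a ball $V$, the \emph{conjugate} $\nu^h$ is $d^n$ times the image of $\nu$ under $\psi\mapsto\psi\circ h$.

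For divisors $D_1,\dots,D_j$, let $[D_1\cdots D_j]$ be their intersection cycle on the open set where they meet properly. For $1\le j\le k$, define a measure on $U$ by
\[
I(\nu_1,\dots,\nu_j)=\int T^{k-j}\wedge[D_1\cdots D_j]\;d\nu_1\cdots d\nu_j .
\]
This makes sense for measures on arbitrary nonzero holomorphic functions. Proper intersections vary continuously, and $T$ has continuous potentials. Hence $I$ is lower semicontinuous under weak convergence of the $\nu_i$, and continuous if $j=1$. The normalization of conjugates is chosen so that
\begin{equation}\label{eq:scaling}
I(\nu_1,\dots,\nu_j)=\rho\,\mu\quad\Longrightarrow\quad I(\nu_1^h,\dots,\nu_j^h)=(\rho\circ h)\,\mu .
\end{equation}

\begin{defi}
Fix a hypersurface $Y\subset X$. A family $\nu$ on a ball $U$ of a cover $p:X'\to X$ is \emph{admissible} if it has the following properties.
\begin{enumerate}
\item[(A1)] $I(\nu)\ne0$.
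\item[(A2)] $I(\nu^{h_1},\dots,\nu^{h_j})\le\mu$ for all $j\le k$ and all inverse branches $h_1,\dots,h_j:V\to U$ of iterates of $f'$.
\item[(A3)] Every plaque is, as a current, a limit of positive combinations of irreducible components of the analytic sets $U\cap p^{-1}(f^n(Y))$, $n\ge0$.
\end{enumerate}
\end{defi}

Properties (A2) and (A3) pass to conjugates, to averages of conjugates, and to restrictions to a smaller ball or a smaller set of functions. An admissible family lifts to any further cover by a local section, once we remove the ramification locus from the Zariski open set in which balls are taken.

\subsection{Construction}
In this subsection we prove the following.

\begin{prop}\label{prop:admissible}
Suppose that $X$, $f$ and $Y$ are defined over a number field $K$, that $\hh(Y)=0$, and that $Y$ is not preperiodic. Then $X$ carries an admissible family.
\end{prop}

Let $\overline L$ be the canonical adelic line bundle of $f$. Let $X_1\to X$ be a finite surjective morphism over $K$ with $X_1$ normal, and let $\overline M$ be the pull-back of $\overline L$. For a cycle $W$ of dimension $i$ on $X_1$, put $\deg W=M^i\cdot W$ and $\hh(W)=\overline M^{i+1}\cdot W$. Thus $\hh(X_1)=0$. A sequence $W_n$ of effective $\Q$-cycles over $K$, of dimension $i$, is \emph{small} if $\deg W_n$ is bounded, $\hh(W_n)\to0$, and each proper subvariety contains no component of $W_n$ for large $n$. For a divisor $H$, let $W\cdot H$ be the closure of the intersection cycle on the smooth locus.

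\begin{lem}\label{lem:equi}
Let $W_n$ be small, with $\deg W_n\to a\deg X_1$.
\begin{enumerate}
\item At every place $v$, we have $c_1(\overline M)_v^i\wedge[W_n]\to a\,c_1(\overline M)_v^k$.
\item If $i\ge1$ and $H$ is an effective divisor with $\hh(H)=0$, then $\hh(W_n\cdot H)\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\overline E$ be a model adelic line bundle on a blow-up of $X_1$. We keep the notation $W_n$ for strict transforms, and we put $b=\overline M^k\cdot\overline E/\deg X_1$. By Yuan's bigness theorem \cite[Theorem 2.2]{Yua} and Minkowski's theorem, for small rational $t$ of either sign, $\overline M+t\overline E$ minus the constant $tb+O(t^2)$ is effective. For large $n$ the corresponding section vanishes on no component of $W_n$. Since $\overline M$ is nef,
\[
\hh(W_n)+t\,\overline M^i\cdot\overline E\cdot W_n\ge\bigl(tb+O(t^2)\bigr)\deg W_n .
\]
It follows that $\overline M^i\cdot\overline E\cdot W_n\to a\,\overline M^k\cdot\overline E$. For model functions this is (1).

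For (2) we may take $H$ prime. Blow up its ideal, and let $E$ be its inverse image. This is an effective Cartier divisor, made of the strict transform of $H$ and of contracted components, so $\hh(E)=0$. Give it model Green functions $g_v\ge0$. The Mahler formula \cite{CLT}, with the usual weights on the places, reads
\begin{align*}
\overline M^k\cdot\overline E&=\sum_v\int g_v\,c_1(\overline M)_v^k,\\
\overline M^i\cdot\overline E\cdot W_n&=\hh(W_n\cdot E)+\sum_v\int_{W_n}g_v\,c_1(\overline M)_v^i .
\end{align*}
Each $g_v$ is lower semicontinuous. By (1) on the blow-up, the lower limit of the second sum is at least $a$ times the first sum. Hence $\limsup\hh(W_n\cdot E)\le0$. Finally $0\le\hh(W_n\cdot H)\le\hh(W_n\cdot E)$.
\end{proof}

The next lemma prevents these intersections from concentrating on a fixed subvariety.

\begin{lem}\label{lem:base}
Suppose that $Y$ is not preperiodic. Then for every $x\in X(\C)$, the Ces\`aro means of $d^{-(k-1)n}\,\#\bigl(Y\cap f^{-n}(x)\bigr)$ tend to $0$.
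\end{lem}

\begin{proof}
For an irreducible subvariety $W$, let $m_n(W)$ be this quantity at a very general point $w\in W$. It is at most $\deg Y$ by B\'ezout's theorem. Let $m(W)$ be the limit of its Ces\`aro means along a fixed nonprincipal ultrafilter. We must show that $m=0$. We have
\begin{equation}\label{eq:rec}
m(W)=d^{1-k}\sum_{f(W')=W}\delta_{W'}\,m(W'),\qquad\sum_{f(W')=W}\delta_{W'}\le d^k,
\end{equation}
where $\delta_{W'}$ is the degree of $W'\to W$. Suppose $m\neq0$, and let $j$ be the least codimension in which it does not vanish. The $f^n(Y)$ are distinct, so $j\ge2$.

We claim that $\sum m(W)^j\deg W<\infty$, the sum being over all $W$ of codimension $j$. Put
\[
P_i=\{(y_1,\dots,y_i)\in Y^i:\ f^{n_1}(y_1)=\dots=f^{n_i}(y_i)\}.
\]
It is finite over $X$. Call a point of $P_i$ \emph{regular} if the local dimension there is at most $k-i$. Suppose that $(y_1,\dots,y_{i-1})$ is regular and that $(y_1,\dots,y_i)$ is not. Then a component of $P_{i-1}$ has an image $W_1\subset X$ of codimension $i-1$, and $y_i$ lies on a component of $Y\cap f^{-n_i}(W_1)$ that dominates $W_1$. For fixed $n_1,\dots,n_{i-1}$, the number of such $y_i$ above $w$ is $O\bigl(d^{(k-1)n_i}m_{n_i}(W_1)\bigr)$, and $m(W_1)=0$ if $i\le j$.

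Divide the number of regular points of $P_j$ above $w$ by $\prod d^{(k-1)n_i}$, and take the Ces\`aro limit in $n_j$, then in $n_{j-1}$, and so on. By the above, the result is $m(W)^j$. These regular points lie on components of $P_j$ of dimension $k-j$ that map onto $W$. Now $P_j$ is cut out in $Y^j$ by sections of $L^{d^{n_1}}\boxtimes\dots\boxtimes L^{d^{n_j}}$. By B\'ezout's inequality, its components have total degree at most $A\prod d^{(k-1)n_i}$. This proves the claim.

Since $\delta_{W'}\deg W=d^{k-j}\deg W'$, H\"older's inequality and \eqref{eq:rec} give
\[
m(W)^j\deg W\le\sum_{f(W')=W}m(W')^j\deg W' .
\]
Summing over $W$ gives the same finite quantity on both sides, so each of these inequalities is an equality. As $j\ge2$, the equality case of H\"older's inequality gives $m(f(W'))=d\,m(W')$ whenever $m(W')>0$. This contradicts the boundedness of $m$.
\end{proof}

Under the hypotheses of Proposition~\ref{prop:admissible}, consider the cycles of degree one
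\[
R_N=\frac1{N\deg Y}\sum_{n=1}^Nd^{-(k-1)n}f^n_*Y .
\]

\begin{lem}\label{lem:plaques}
There are a ball $U$ and finitely supported families $\nu_N$ on $U$ such that
\begin{enumerate}
\item $\int[D]\,d\nu_N\le[R_N]$ on $U$;
\item $\nu_N\{D\ni x\}\to0$ for every $x\in U$;
\item a subsequence of $\nu_N$ converges to a family $\nu$ with $I(\nu)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
A finite linear projection $X\to\PP^k$ gives affine coordinates on a ball $3U_0$ with $\mu(U_0)>0$. We may take them of norm at most $1$ there. Let $\widetilde Y$ be a resolution of $Y$, let $\phi:\widetilde Y\to X$ be induced by $f^n$, and put $d_n=d^{(k-1)n}$. We pull back $\beta$ and $T$ by $\phi$ without changing notation. By Lemma~\ref{lem:equi}(1), the $T^{k-1}$-mass of $\phi^{-1}(U_0)$ is at least $c\,d_n$ for large $n$. We will show that half of this mass lies on graphs of uniform size.

\smallskip\noindent
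\textbf{Step 1. A function measuring the size of graphs.}
Make a generic unitary change of coordinates, and write the new ones as $(z,w)\in\C^{k-1}\times\C$. Then $z$ defines a generically finite morphism $\widetilde Y\to\PP^{k-1}$. Let $\Bcal$ be the sum of its ramification divisor, of the divisors $z=\infty$, $w=2$ and $w=3$, and of a fixed ample divisor. The ramification divisor has class $K_{\widetilde Y}+kd^nL$, so $\Bcal\cdot(d^nL)^{k-2}\le Ad_n$.

The affine variety $\widetilde Y\setminus\Bcal$ is a Stein Riemann domain over $\C^{k-1}$. Let $\delta$ be its boundary distance, and let $\delta_v$ be its boundary distance in the direction $v$. Put $\varphi=\log^+(1/\delta)$. By Oka's theorem, $\varphi$ is plurisubharmonic off $\Bcal$. By the inverse function theorem, $\delta$ is locally bounded below on $\phi^{-1}(3U_0)$ by a multiple of $|s|^2$, where $s$ is an equation of $\Bcal$. So on this set
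\begin{equation}\label{eq:dsh}
dd^c\varphi+2[\Bcal]\ge0 .
\end{equation}

\smallskip\noindent
\textbf{Step 2. The integral of $\varphi$ against volume.}
Consider the curve above a general line of unit direction $v$. A point of it with $\delta_v<\rho$ is joined to a point of $\Bcal$ by the lift of a segment of length less than $\rho$. The local degrees of $z$ at the points of $\Bcal$ on this curve add up to at most $Ad_n$. So the set $\{\delta_v<\rho\}$ has area at most $Ad_n\rho^2$ for the metric $|dz|$.

The function $v\mapsto-\log\delta_v$ is plurisubharmonic and logarithmically homogeneous. Hence its maximum $-\log\delta$ on the unit sphere exceeds its mean by at most a constant. Jensen's inequality and Fubini's theorem now give
\[
\int_{\phi^{-1}(3U_0)}e^{\varphi}\,z^*\mathrm{vol}\le Ad_n .
\]
Let $\mathcal J\le1$ be the density of $z^*\mathrm{vol}$ with respect to the induced Euclidean volume. We have $\varphi\le\log(1/\mathcal J)+\mathcal Je^{\varphi}$, and the mean of $\log(1/\mathcal J)$ over the unitary group is a constant. So for a suitable choice of coordinates, depending on $n$,
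\[
\int_{\phi^{-1}(3U_0)}\varphi\,\beta^{k-1}\le Ad_n .
\]

\smallskip\noindent
\textbf{Step 3. From volume to $T^{k-1}$.}
Let $U_1\Subset U_2\Subset U_3\subset3U_0$ be concentric balls, and let $S=T^i\wedge\beta^{k-2-i}$. Taking a maximum, modify a potential of $T$ outside $U_1$ so that it equals a smooth plurisubharmonic function near $\partial U_2$. Integrating by parts twice and using \eqref{eq:dsh}, we get
\begin{align*}
\int_{\phi^{-1}(U_1)}\varphi\,T\wedge S&\le A\int_{\phi^{-1}(U_2)}\bigl(\varphi\,\beta+dd^c\varphi+2[\Bcal]\bigr)\wedge S\\
&\le A\int_{\phi^{-1}(U_3)}\bigl(\varphi\,\beta+[\Bcal]\bigr)\wedge S .
\end{align*}
The mass of $[\Bcal]\wedge S$ is at most $Ad_n$. After $k-1$ such steps, $\int_{\phi^{-1}(U_0)}\varphi\,T^{k-1}\le Ad_n$.

\smallskip\noindent
\textbf{Step 4. The families.}
By Markov's inequality, $\delta\ge c$ on a subset of $\phi^{-1}(U_0)$ of $T^{k-1}$-mass at least $c\,d_n$. Each point of this subset has a neighborhood that $\phi$ embeds as a graph $w=\gamma(z)$ over a ball of radius $c$. The functions $\gamma$ omit $2$ and $3$ and are bounded at the center, so they form a relatively compact set by Montel's theorem.

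Cover $\overline{U_0}$ by finitely many balls $\frac12U$, with $U$ much smaller than these graphs. For each $U$ and each $n\le N$, consider the components of $\phi^{-1}(U)$ that contain such a point above $\frac12U$. For each of them, give the function $w-\gamma(z)$ the weight $1/(Nd_n\deg Y)$. This defines $\nu_N$. Property (1) is clear, and it bounds the mass of $\nu_N$. The components are disjoint in the normalization of $Y$, so (2) follows from Lemma~\ref{lem:base}. Property (3) holds for at least one of the balls $U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:admissible}]
The family $\nu$ of Lemma~\ref{lem:plaques} satisfies (A1) and (A3). We prove (A2). All indices $N$ below belong to the subsequence that defines $\nu$.

Let $h_i:V\to U$ be an inverse branch of $f^{n_i}$, for $1\le i\le j$. Let $X_1$ be the normalization of the component of
\[
\{(x_1,\dots,x_j)\in X^j:\ f^{n_1}(x_1)=\dots=f^{n_j}(x_j)\}
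\]
that contains $(h_1,\dots,h_j)(V)$. Enlarge $K$ so that $X_1$ is defined over it. We regard $V$ as an open subset of $X_1$. If $p_i$ denotes the $i$-th projection, then $\overline M=d^{n_i}p_i^*\overline L$ does not depend on $i$, and $c_1(\overline M)=T$ on $V$. Put
\[
H_i=d^{n_i}p_i^*R_{N_i}.
\]
This divisor has height zero, and on $V$ it dominates $\int[D]\,d\nu_{N_i}^{h_i}$. A hypersurface of $X$ of degree $e$ lies in a hypersurface section of degree $e$. So $H_i$ is dominated by an effective $\Q$-divisor equivalent to $M$.

Fix a smaller ball $V'\Subset V$ and a proper subvariety $\Sigma\subset X_1$. Call a tuple of plaques $(D_1,\dots,D_i)$ \emph{$\Sigma$-good} if, near $\overline{V'}$, its intersection is proper and has no component in $\Sigma$. We claim that
\begin{equation}\label{eq:good}
\limsup_{N_i}\cdots\limsup_{N_1}\ \bigl(\nu^{h_1}_{N_1}\otimes\dots\otimes\nu^{h_i}_{N_i}\bigr)\{\text{not $\Sigma$-good}\}=0 .
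\end{equation}
Indeed, suppose that $(D_{l+1},\dots,D_i)$ is good, with intersection $\Lambda$, and that $(D_l,\dots,D_i)$ is not. Then $D_l$ contains one of the finitely many components of $\Lambda$ or of $\Lambda\cap\Sigma$ that meet $\overline{V'}$. By Lemma~\ref{lem:plaques}(2), the mass of such $D_l$ tends to $0$ as $N_l\to\infty$.

Given proper subvarieties $\Sigma_1,\dots,\Sigma_j$ over $K$, put $W_0=X_1$, and let $W_i$ be $W_{i-1}\cdot H_i$ with the components contained in $\Sigma_i$ removed. We choose the parameters in descending order, starting from an arbitrary $\Sigma_j$ and an arbitrary $\eps_j>0$. Once $\Sigma_i$ and $\eps_i$ are fixed, we take $N_i$ large. By Lemma~\ref{lem:equi}(2), we can then choose $\Sigma_{i-1}$ and $\eps_{i-1}$ so that $\hh(W_{i-1})<\eps_{i-1}$ implies $\hh(W_i)<\eps_i$. We also include in $\Sigma_{i-1}$ the divisor dominating $H_i$, so that $\deg W_i\le\deg W_{i-1}$. By \eqref{eq:good}, the successive $N_i$ can be taken so large that, outside a set of tuples of mass less than $\eps_j$, each $(D_1,\dots,D_i)$ is $\Sigma_i$-good. On $V'$, the cycle $W_j$ dominates the integral of $[D_1\cdots D_j]$ over the remaining tuples.

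Now let $\eps_j\to0$, and let $\Sigma_j$ exhaust the proper subvarieties over $K$. The cycles $W_j$ form a small sequence of degree at most $\deg X_1$. By Lemma~\ref{lem:equi}(1), every limit of $T^{k-j}\wedge[W_j]$ is at most $\mu$ on $V$. Lower semicontinuity of $I$ gives (A2).
\end{proof}

\subsection{Renormalization}

\begin{lem}\label{lem:zoom}
Let $\nu_1,\dots,\nu_j$ be families on $U$. For infinitely many $n$, let $\chi_n,\chi'_n:X\to[0,1]$ be Borel functions supported in a fixed compact subset of $U$, with $\int\chi_n\,d\mu\ge c$ and $\int\chi'_n\,d\mu\to0$. Then there are a box and a positive measure set of $(h_n)\in\Omega$ for each of which the following hold along a subsequence.
\begin{enumerate}
\item $\int_B\chi_n\circ h_n\,d\mu\ge c$, and $\chi'_n\circ h_n\to0$ almost everywhere on $B$.
\item Restrict $\nu_i^{h_n}$ to the functions that have a zero in $\overline B$, and normalize them to have supremum $1$ on $B$. These measures converge to a finite measure $\nu_i^\infty$ on polynomials of bounded degree in a chart, and $I(\nu_i^{h_n})\to I(\nu_i^\infty)$ on $B$.
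\item If $\nu_i$ satisfies \textup{(A2)} and \textup{(A3)}, every open set charged by $I(\nu_i^\infty)$ contains a ball with a finite-dimensional admissible family, whose plaques are zero sets of functions in $\supp\nu_i^\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Finitely many boxes cover the natural extension up to measure $c/2$. So for one of them and infinitely many $n$, we have $\iint\chi_n\circ h_n\,d\mu\,dP\ge c$, while $\iint\chi_n'\circ h_n\,d\mu\,dP\to0$.

On a compact subset of $U$, the integral of $f^{n*}\beta^{k-1}$ over a plaque $D$ is at most $Ad^{(k-1)n}$, by the Chern--Levine--Nirenberg inequality. Each branch for which $h_n(\overline B)$ meets $D$ there contributes at least $c$, by Lelong's inequality in $2B$. So there are at most $Ad^{(k-1)n}$ such branches, and the $P$-integral of the masses in (2) is at most $A\,d^{-kn}d^nd^{(k-1)n}=A$. Markov's inequality and Fatou's lemma now give a positive measure set of $(h_n)$ for which, along a subsequence, (1) holds and these masses are bounded. Lemma~\ref{lem:normal}(1) gives (2).

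A conjugate of $\nu_i^{h_n}$ is a conjugate of $\nu_i$. By lower semicontinuity, $\nu_i^\infty$ therefore satisfies the inequalities (A2). Its divisors satisfy (A3). Replacing each polynomial by its reduced part only decreases the intersection cycles. The measure $T^{k-1}\wedge[D]$ does not charge the singular locus of $D$. So we can restrict to a small ball, and to a compact set of reduced polynomials having no critical point and a connected zero set there, while keeping (A1). This proves (3).
\end{proof}

We always choose $(h_n)$ so that the backward orbit $(h_n(y))$ is Oseledets regular for almost every $y\in B$. To \emph{renormalize at} a compact set $K\subset U$ with $\mu(K)>0$ means to apply the lemma with $\chi_n=\mathbf 1_K$ and $\chi_n'$ the indicator function of $\{0<\dist(\cdot,K)<1/n\}$. Then $h_n(y)\in K$ for almost every $y\in B$ and all large $n$ in the subsequence, and we may assume that $h_n(B)$ converges to a point $x_*\in K$. By \eqref{eq:scaling}, if $I(\nu)\ge c\mu$ on $K$, then $I(\nu^\infty)\ge c\mu$ on $B$.

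\begin{lem}\label{lem:sard}
Let $\nu_1,\dots,\nu_j$ be finite-dimensional families on $U$. There is a $\mu$-null set $\Ecal$ such that almost every tuple of plaques is transverse at all its common points outside $\Ecal$.
\end{lem}

\begin{proof}
Write $\nu_i$ as a countable sum of measures, each carried by a complex manifold of functions and giving no mass to its submanifolds of positive codimension. We may assume that there is a single manifold $S_i$. Let $\Ecal$ be the union of the sets of critical values of the projections $\{(x,\psi)\in U\times S_i:\psi(x)=0\}\to U$. It lies in a countable union of submanifolds of positive codimension, so it is $\mu$-null.

Where these projections are submersions, the equations $\psi_1(x)=\dots=\psi_j(x)=0$ define a manifold in $U\times\prod S_i$. Its projection to $\prod S_i$ is critical exactly where the $d\psi_i(x)$ are dependent. The critical values again lie in countably many submanifolds of positive codimension, and these are null for $\nu_1\otimes\dots\otimes\nu_j$ by Fubini's theorem.
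\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:skew}}
\subsection{An admissible family gives a factor}
We begin with the key theorem. It holds over $\C$ and uses no arithmetic.

\begin{thm}\label{thm:key}
Suppose that $X$ carries an admissible family. Then some cover has a factor $\pi:X'\dashrightarrow Z$ and an admissible family such that $\pi$ has rank less than $\dim Z$ on every plaque. Moreover, either $Z=\PP^1$, or $g$ is the power map on $Z=(\PP^1)^b$, or the factor is abelian.
\end{thm}

\begin{proof}
Call a family \emph{saturated} for a foliation if its plaques are unions of local leaves. Consider all invariant algebraic foliations, on all covers, that have a saturated finite-dimensional admissible family. By Lemma~\ref{lem:zoom}, the foliation by points is one of them. Choose one, $\Gcal$, of minimal codimension $r\ge1$, and replace $(X,f,d)$ by the corresponding cover. Let $\Ncal$ be the conormal bundle of $\Gcal$, and let $t$ denote a local submersion to $\C^r$ defining $\Gcal$. After shrinking the ball, we take the functions of a saturated family to be functions of $t$.

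In this proof, a \emph{good} family is a saturated finite-dimensional admissible family. For a good family $\nu$, lift each measure $T^{k-1}\wedge[D]$ to $\PP(\Ncal)$ by the conormal line of $D$, and integrate. This gives a measure $\mfr_\nu$ on $\PP(\Ncal)$ which projects to $I(\nu)\le\mu$.

\smallskip\noindent
\textbf{Step 1. The conormals of the conjugates of a good family span $\Ncal$.}
Let $\nu$ be a good family on $U$. Let $\Ncal'_x\subset\Ncal_x$ be spanned by the conormals at $x$ of all plaques through $x$ of all conjugates of $\nu$. We have $\Ncal'_x\subset f^*\Ncal'_{f(x)}$ at a general point. By ergodicity, $\Ncal'$ is invariant and has constant rank $r'\ge1$ almost everywhere. Suppose that $r'<r$.

At a typical peak point $x\in U$, choose $r'$ transverse plaques. Choose a ball $V\subset U$ of the basis, containing $x$, in which their intersection $\Lambda_x$ is smooth and connected. We claim that a plaque of $\nu$ meeting $\Lambda_x\cap O_V$ contains $\Lambda_x$. Otherwise we have $r'+1$ plaques that meet properly, and their intersection has positive mass by Lemma~\ref{lem:peak}. By lower semicontinuity, the corresponding conjugates satisfy $I(\nu_1,\dots,\nu_{r'+1})\ne0$. By (A2) and Lemma~\ref{lem:sard}, the points lying on $r'+1$ transverse plaques then have positive $\mu$-measure. This contradicts the definition of $r'$.

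So there is a compact set $K$ of positive measure, on which $I(\nu)\ge c\mu$, with the following property. For $x\in K$, the manifold $\Lambda_x$ contains a ball around $x$ of uniform size on which each $\psi\in\supp\nu$ either vanishes identically or has no zero. In the second case, Harnack's inequality gives
\begin{equation}\label{eq:harnack}
\bigl\|d\log\psi|_{T_x\Lambda_x}\bigr\|\le A\log\bigl(A/|\psi(x)|\bigr).
\end{equation}
Renormalize at $K$, and let $\Phi\in\supp\nu^\infty$ be the limit of the normalized functions $\psi_n\circ h_n$. For almost every $y\in B$ we have $\Phi(y)\neq0$, so $|\psi_n(h_n(y))|\ge e^{-An}$. The right-hand side of \eqref{eq:harnack} at $h_n(y)$ is then $O(n)$, whereas $\|Dh_n(y)\|\le Ae^{-cn}$. Since $T\Lambda=(\Ncal')^\perp$ is invariant, we obtain $d\Phi(y)\in\Ncal'_y$ almost everywhere.

Consider the holomorphic functions, on balls in $B$ that meet $J$, whose differential lies in $\Ncal'$ almost everywhere. Choose a ball on which the number $r''\le r'$ of functionally independent ones is maximal. After shrinking this ball, they define a nonsingular foliation $\Gcal'$ of codimension $r''$. By maximality, every function of this kind on a smaller ball meeting $J$ is a first integral of $\Gcal'$. So inverse branches preserve $\Gcal'$, and each $\Phi$ is a first integral. Lemmas~\ref{lem:alg} and~\ref{lem:zoom}(3) now contradict the minimality of $r$. Hence $r'=r$.

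Take $r$ transverse plaques at a peak point, and restrict the corresponding conjugates to a small ball and to small neighborhoods of their defining functions. We obtain families $\nu_1,\dots,\nu_r$ with $I(\nu_1,\dots,\nu_r)\ne0$, such that every tuple $(\psi_1,\dots,\psi_r)$ is an injective function of $t$. Call this a \emph{grid} for $\nu$. By Lemma~\ref{lem:normal}(3), when a grid is renormalized,
\begin{equation}\label{eq:grid}
\text{each tuple of plaques meets along at most one fiber of $\xi$.}
\end{equation}
In particular, these intersections have bounded $T^{k-r}$-mass in $B$.

\smallskip\noindent
\textbf{Step 2. For a good family $\nu$, the measure $\mfr_\nu$ is not carried by an invariant measurable subbundle $\Ncal'\subsetneq\Ncal$.}
Take a grid. By Lusin's theorem, after restricting and renumbering it, there is a compact set $K$ of positive measure such that $I(\nu_1,\dots,\nu_r)\ge c\mu$ on $K$, and $d\psi(x)\notin\Ncal'_x$ for all $x\in K$ and $\psi\in\supp\nu_1$. It suffices to show that $I(\nu_1)$ charges $K$.

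Renormalize at $K$, and fix a compact set $C\subset O_B$ of positive measure. By \eqref{eq:scaling} and \eqref{eq:grid}, and because all the masses are bounded above, the $\nu_1^{h_n}$-mass of the plaques meeting $C$ is bounded below. Lemma~\ref{lem:peak} gives $I(\nu_1^\infty)\neq0$. Since $I(\nu_1^{h_n})\le\mu$ and $\mu(B\setminus h_n^{-1}(K))\to0$, the measure $I(\nu_1^{h_n})$ charges $h_n^{-1}(K)$ for large $n$. So $I(\nu_1)$ charges $K$.

\smallskip\noindent
\textbf{Step 3. All the Lyapunov exponents on $TX/\Gcal$ are equal.}
Over the natural extension write $TX/\Gcal=E\oplus E^+$, where $E$ is the Oseledets space of the smallest exponent $\lambda$ and $E^+$ is the sum of the others. The space $E$ depends only on the point of $X$. Apply Step 2 to the annihilator of $E$. After restriction, we get a good family $\nu$ and a compact set $K$ of positive measure on which $I(\nu)\ge c\mu$ and
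\begin{equation}\label{eq:slow}
\bigl\|d\psi(x)|_{E_x}\bigr\|\ge c\qquad(x\in K,\ \psi\in\supp\nu).
\end{equation}
Renormalize at $K$. By \eqref{eq:slow}, $\|\psi\circ h_n\|_B\ge e^{-n(\lambda+o(1))}$. By Lemma~\ref{lem:normal}(2), the limit functions are nonconstant affine functions of $\xi$, so $\nu^\infty$ is a good family. Vectors in $E^+$ are contracted by $Dh_n$ at a faster rate. Hence, at almost every $y$, the differentials of all the limit functions vanish on $E^+$, and so they do not vanish on $E_y$.

Now take a grid $\nu_1,\dots,\nu_r$ for $\nu^\infty$. All $r$ families satisfy \eqref{eq:slow} on a compact set where $I(\nu_1,\dots,\nu_r)\ge c\mu$. Renormalize again there. As before, the limit families are finite-dimensional, and their differentials vanish on $E^+$.

View $I(\nu_1^{h_n},\dots,\nu_r^{h_n})$ as a measure on tuples $(y,\psi_1,\dots,\psi_r)$ with $\psi_i(y)=0$, and take a limit. The limit is nonzero. Its projection to $y$ is at most $\mu$. By \eqref{eq:grid}, its projection to $(\psi_1,\dots,\psi_r)$ is at most $A\,\nu_1^\infty\otimes\dots\otimes\nu_r^\infty$. By Lemma~\ref{lem:sard}, the $r$ covectors $d\psi_i(y)$ are almost surely independent. They all vanish on $E^+$, so $E^+=0$.

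From now on, every renormalization of a good family $\nu$ converges to a measure on nonconstant affine functions of $\xi$, and $\mfr_{\nu^{h_n}}\to\mfr_{\nu^\infty}$ over $B$.

\smallskip\noindent
\textbf{Step 4. The bundle $\Ncal$ has an invariant measurable conformal structure.}
By a conformal structure we mean a Hermitian metric up to scale. Let $\nu$ be a good family. Restrict $\mfr_\nu$ above a compact set $K_0$ of positive mass, push it forward by the iterates of $f$, and take a limit $\mfr$ of the Ces\`aro means. All these measures project to at most $\mu$. So by Lusin's theorem, the convergence holds for bounded test functions that are measurable in $x$ and continuous on the fibers. Thus $\mfr$ is nonzero and invariant. Write $\mfr=\int\mfr_x\,d\mu$.

We need the following property.
\begin{enumerate}
\item[($*$)] Let $C\subset\PP(\Ncal)$ be a Borel set with closed fibers. If $\mfr$ charges $C$, then so does $\mfr_{\nu'}$ for some good family $\nu'$. If $\mfr$ is carried by $C$, then $\nu'$ can be chosen so that $\mfr_{\nu'}$ is carried by $C$.
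\end{enumerate}
Indeed, along a sequence of integers $n$, a part of $\mfr_\nu$ above $K_0$ of mass at least $\mfr(C)-o(1)$ is sent by $f^n$ within fiberwise distance $o(1)$ of $C$. Apply Lemma~\ref{lem:zoom}, taking for $\chi_n$ the density of the projection of this part. In the second case, take for $\chi'_n$ the density of the rest of $I(\nu)$ on the $1/n$-neighborhood of $K_0$. Then $\nu'=\nu^\infty$ has the required property.

Ledrappier's invariance principle (\cite{Led}, \cite[Theorem 7.2]{Via}) states that if all the exponents of an integrable linear cocycle are equal, then the conditional measures of any invariant measure on the projectivized bundle are equivariant. By Step 3, $f$ therefore sends $\mfr_x$ to $\mfr_{f(x)}$. By ($*$) and Step 2, the support of $\mfr_x$ spans $\Ncal_x$.

There is a unique decomposition $\mfr_x=\sum_H\mfr_x^H$ over countably many subspaces $H\subset\Ncal_x$, where $\mfr_x^H$ is carried by $\PP(H)$ and charges no proper subspace. For small $\eps$, the subspaces whose part has mass at least $\eps$ form a finite invariant set $\mathcal H_x$ that spans $\Ncal_x$. Each $H\in\mathcal H_x$ has a canonical conformal structure: the unique one for which the $\mfr_x^H$-mean of the orthogonal projections onto lines is scalar.

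Renormalize at a compact set on which the subspaces $H_1(x),H_2(x),\dots$ of $\mathcal H_x$, and their conformal structures, are continuous. By Lemma~\ref{lem:normal}(2), there are $s_n>0$ and a nonzero linear map $M$ such that, along a subsequence,
\begin{equation}\label{eq:linear}
s_n^{-1}D(t\circ h_n)\longrightarrow M\circ D\xi .
\end{equation}
The transpose of $M$ is nonzero on some $H_i(x_*)$, because these subspaces span. It is a limit of conformal maps there, so it is injective on $H_i(x_*)$. For almost every $y\in B$, the subspaces $h_n^*H_i(h_n(y))$ belong to the finite set $\mathcal H_y$, and they converge to
\[
H'(y)=(M\circ D\xi(y))^*H_i(x_*).
\]
So $H'(y)\in\mathcal H_y$. Moreover $H'$ is the conormal bundle of a holomorphic foliation $\Gcal'$ on $B$.

Each pull-back of $H'$ by an inverse branch is again a holomorphic section of $\mathcal H$, so there are finitely many of them, and Lemma~\ref{lem:alg} applies to $\Gcal'$. By ($*$), there is a good family $\nu'$ such that $\mfr_{\nu'}$ charges $\PP(H')$. The measure $T^{k-1}\wedge[D]$ charges no proper analytic subset of $D$. So a restriction of $\nu'$ is admissible and saturated for $\Gcal'$. By minimality of $r$, we have $H'=\Ncal$. Thus $\Ncal_x\in\mathcal H_x$ almost everywhere, which gives the conformal structure.

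\smallskip\noindent
\textbf{Step 5. If $r\ge2$, the transverse dynamics is affine.}
The support of $\mfr_x$ contains $r+1$ lines in general position, and $\mfr$ is a limit of averages of measures $\mfr_{\nu^h}$. So we can replace $\nu$ by an average of finitely many conjugates on a common ball, in such a way that the support of the conditional measure $\mfr_{\nu,x}$ contains such lines for all $x$ in a set of positive measure. Lift the transverse part of $I(\nu,\dots,\nu)$, with $r$ entries, by the $r$ conormal lines, and write the result as $\int\mfr^{(r)}_{\nu,x}\,d\mu$.

Renormalize at a compact subset on which $\mfr_{\nu,x}$, $\mfr^{(r)}_{\nu,x}$ and the conformal structure are continuous. The map $M$ in \eqref{eq:linear} is now invertible. In the trivialization of $\Ncal$ by $d\xi$, the conformal structure is therefore constant almost everywhere on $B$. By \eqref{eq:scaling}, so are $\mfr_{\nu^\infty,y}=:\sigma$ and $\mfr^{(r)}_{\nu^\infty,y}$.

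Disintegrate $\nu^\infty$ according to the direction $\theta$ of its hyperplanes $\{\theta\circ\xi=a\}$. We obtain measures $m_\theta$ on parallel hyperplanes such that, for $\sigma$-almost all $\theta$ and almost all independent tuples,
\begin{equation}\label{eq:product}
I(m_\theta)=\mu,\qquad I(m_{\theta_1},\dots,m_{\theta_r})=c(\theta_1,\dots,\theta_r)\,\mu\qquad\text{on }B .
\end{equation}
Choose typical linear forms $\theta_0,\dots,\theta_r$ in general position, scaled so that $\theta_0=\theta_1+\dots+\theta_r$. View $m_i=m_{\theta_i}$ as a measure in the variable $a\in\C$. Pick $y_0\in J\cap O_B$, and translate so that $\xi(y_0)=0$. By \eqref{eq:product}, the point $0$ is in the support of $m_i$ and is not an atom.

The fibers of $\xi$ over a neighborhood of $0$ have positive $T^{k-r}$-mass. Pushing \eqref{eq:product} forward by $\xi$, we see that the product of any $r$ of the $m_i$, taken in the coordinates $\theta_i$, is the same measure near $0\in\C^r$, up to a constant. We now argue as in the Kac--Bernstein theorem. Comparing the products that omit $m_0$ and $m_1$ gives
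\[
m_1=c\,m_0(\,\cdot+a_2+\dots+a_r)\quad\text{near }0
\]
for almost all small $a_i$, hence by continuity for all small $a_i\in\supp m_i$. Taking all $a_i=0$, and using symmetry, shows that the $m_i$ are proportional near $0$. Taking $a_2$ arbitrary shows that $m_0$ is locally invariant under translation by its own support. So near $0$ it is a Haar measure on $\C$ or on a real line. Thus, on a smaller ball $B_0$ around $y_0$,
\begin{equation}\label{eq:haar}
\mu=\xi^*\Leb_W\wedge\,T^{k-r},
\end{equation}
where $W$ is either $\C^r$ or a totally real subspace of dimension $r$.

Let $h:B'\to B_0$ be an inverse branch of $f^n$ on a ball $B'\subset B_0$ meeting $J$. Near a peak point, $\xi\circ h=\tau_h\circ\xi$ for a holomorphic germ $\tau_h$. By \eqref{eq:haar}, $\tau_h^*\Leb_W=d^{-rn}\Leb_W$. The differential of $\tau_h$ is conformal along $W$. So $\tau_h|_W$ multiplies a Euclidean metric by a constant, and it is therefore affine. Hence $\tau_h$ is a complex affine similarity whose ratio depends only on $n$, and $\xi\circ h=\tau_h\circ\xi$ on all of $B'$.

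\smallskip\noindent
\textbf{Step 6. If $r\ge2$, then on a cover $\Gcal$ is an intersection of invariant foliations of codimension one.}
Let $\Gamma$ be the group of affine isometries $\tau$ such that $\tau\circ\xi$ is an analytic continuation of $\xi$ along a loop in the smooth locus of $X$. Let $h,h'$ be two branches as above of the same iterate $f^n$. Continuation along the image under $f^n$ of a general path in $B_0$ from $h(y)$ to $h'(y)$ turns $\xi$ into $\tau_h^{-1}\tau_{h'}\circ\xi$. So $\tau_h^{-1}\tau_{h'}\in\Gamma$.

We claim that finitely generated subgroups of $\Gamma$ have polynomial growth. The argument is the classical one for expanding maps \cite{Shu}. Choose a box with ball $B'\subset B_0$ and with $P(\Omega)$ close to $1$. Represent a word of length $\ell$ by a loop based in $B'$, made of $O(\ell)$ segments in a fixed finite set of charts, with vertices chosen at random in small balls. Summing over all local inverse branches of $f^n$, we have
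\[
\int\sum_h\|Dh\|^2\,\beta^k\le A\int\beta\wedge f^{n*}\beta^{k-1}\le Ad^{(k-1)n}.
\]
By the Cauchy--Schwarz inequality, for some choice of the vertices the $d^{kn}$ lifts of the loop have mean length at most $A\ell d^{-n/2}$. Lifting along the loop permutes the branches at the base point. Take $n=2\log_d\ell+O(1)$, with a large constant. By \eqref{eq:many}, some lift stays in $B_0$ and joins two branches $h,h':B'\to B_0$ of the box. The word then equals $\tau_h^{-1}\tau_{h'}$. So words of length $\ell$ take at most $d^{2kn}\le A\ell^{4k}$ values, which proves the claim.

By the Tits alternative \cite{Tit}, the group of linear parts of $\Gamma$ is virtually solvable. So is its closure $\overline\Gamma\subset U(r)$. Take a branch $h_0:B'\to B'$ of an iterate $f^m$. Pushing loops forward by $f^m$ shows that $\tau_{h_0}^{-1}\Gamma\tau_{h_0}\subset\Gamma$. So the unitary part of $\tau_{h_0}$ normalizes $\overline\Gamma$. The compact group they generate is virtually solvable, so its identity component is a torus.

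Let $\xi_1,\dots,\xi_r$ be the components of $\xi$ in a basis that diagonalizes this torus. Every branch $h$ of $f^{mj}$ as above has $\tau_h\in\tau_{h_0}^j\Gamma$. So each foliation $\Fcal_i=\{d\xi_i=0\}$ has finitely many pull-backs by such branches. By Lemma~\ref{lem:alg}, the $\Fcal_i$ are algebraic and invariant on a cover, and their conormals span $\Ncal$.

\smallskip\noindent
\textbf{Step 7. Conclusion.}
Apply Lemma~\ref{lem:codim1} to $\Fcal_1=\Gcal$ if $r=1$, and to $\Fcal_1,\dots,\Fcal_r$ if $r\ge2$. If $r=1$ and (a) holds, we have the required factor.

If $r\ge2$, case (a) cannot occur. Indeed, $\pi_*\mu$ has no atom and has constant Jacobian $d$, so it is proportional to the measure of maximal entropy of $g$. Locally $\pi$ is a function of $\xi_i$. By \eqref{eq:haar}, a nonzero part of $\pi_*\mu$ is absolutely continuous with respect to area, or to length on an analytic arc. This ergodic measure then has dimension $2$ or $1$ respectively, which contradicts Theorem~\ref{thm:Zdunik}.

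The exponent transverse to $\Fcal_i$ is $\frac12\log d$ in case (b), and $\log d$ in case (c). By Step 3, all the $\Fcal_i$ are in the same case. In case (b), let $\pi$ be the Albanese map. In case (c), let $\pi=(u_1,\dots,u_b)$ be a maximal set of the functions occurring in (c) that is multiplicatively independent modulo constants. The closure of its image is invariant under the power map, so it is a torsion coset \cite{Lau}, and hence $\pi$ is dominant. In both cases $\Ncal\subset\pi^*\Omega^1_Z$. So $\pi$ has rank less than $\dim Z$ on every saturated plaque.
\end{proof}

\subsection{Proof of (1)$\Rightarrow$(2)$\Rightarrow$(3)}
The periodic points of a polarized endomorphism are Zariski dense \cite[Theorem 5.1]{Fak03}. So preperiodic points are dense in every preperiodic subvariety, which settles ($\dagger1$).

In case ($\dagger2$), replace $X'$ by the normalized graph of $\pi$. The induced endomorphism is polarized, hence finite and open. It therefore maps each irreducible component of a fiber of $\pi$ onto an irreducible component of a fiber. So the components of the fibers over torsion points are preperiodic. Over a general point of the divisor $\pi(Y')$, the fiber of $Y'$ is a union of components of the fiber of $\pi$. Thus preperiodic points are dense in $Y'$, and so in $Y$.

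The implication (2)$\Rightarrow$(3) is \cite[Theorem 1.10]{Zha95b}.

\subsection{Proof of (3)$\Rightarrow$(1)}\label{sec:31}
Suppose that $\hh(Y)=0$ and that $Y$ is not preperiodic. Proposition~\ref{prop:admissible} and Theorem~\ref{thm:key} give a cover $p:X'\to X$ with $p\circ f'=f^m\circ p$, a factor $\pi:X'\dashrightarrow Z$, and an admissible family.

\smallskip\noindent
\textbf{Step 1. The cover and the factor are defined over $\Qbar$.}
Periodic subvarieties are defined over $\Qbar$, since their periodic points are dense and algebraic. If $p$ ramifies along $f'(E)$, for a prime divisor $E$, then either $p$ ramifies along $E$ or $f^m$ ramifies along $p(E)$. Going backwards, we see that each branch divisor of $p$ is a forward image of a critical or a periodic divisor. So $X'$ is defined over $\Qbar$, and so is $f'$, which is one of finitely many lifts of $f^m$.

The Albanese map is then defined over $\Qbar$. So is a pencil with infinitely many periodic members. The same holds for the functions $u_i$, because their divisors are totally invariant and $u_i\circ f'=u_i^{d^m}$.

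\smallskip\noindent
\textbf{Step 2. Some component of some $p^{-1}(f^n(Y))$ does not dominate $Z$.}
As $f'$ is finite and $X'$ is normal, the domain of definition of $\pi$ is forward invariant. On this domain the Weil heights satisfy $h\circ\pi\le Ah+A$. Iterating gives
\begin{equation}\label{eq:heights}
\hh_g\circ\pi\le A\,\hh_{f'} .
\end{equation}
Let $Y'$ be a component of $p^{-1}(f^n(Y))$ that dominates $Z$. Put $b=\dim Z$, and let $T_Z$ be the Green current of $g$. Take a generic sequence of points of $Y'$ with $\hh_{f'}\to0$. By \eqref{eq:heights}, we also have $\hh_{f'}+s\,\hh_g\circ\pi\to0$ for every rational $s>0$. By Yuan's equidistribution theorem \cite[Theorem 3.1]{Yua} on the graph of $\pi|_{Y'}$, the measures $(T+s\,\pi^*T_Z)^{k-1}\wedge[Y']$ are all proportional. Comparing the coefficients of $1$ and $s^b$ gives
\begin{equation}\label{eq:kappa}
\pi^*T_Z^b\wedge T^{k-1-b}\wedge[Y']=\kappa\,T^{k-1}\wedge[Y'] .
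\end{equation}
The constant $\kappa$ is a ratio of intersection numbers. It is positive because $Y'$ dominates $Z$, and it is unchanged when $Y'$ is replaced by $f'(Y')$.

The map $f'$ is bijective between general fibers of $p$, and $p$ is open. So $f'$ maps every fiber of $p$ onto a fiber. Hence all the components of all the $p^{-1}(f^n(Y))$ are forward images of the finitely many with $n<m$. If they all dominate $Z$, then \eqref{eq:kappa} holds for all of them with $\kappa\ge\kappa_0>0$. By (A3), every plaque $D$ then satisfies
\[
\pi^*T_Z^b\wedge T^{k-1-b}\wedge[D]\ge\kappa_0\,T^{k-1}\wedge[D]
\]
where $\pi$ is defined. The left-hand side vanishes, since $\pi|_D$ has rank less than $b$. This contradicts (A1).

\smallskip\noindent
\textbf{Step 3. Conclusion.}
Let $Y'$ be a component with $W=\overline{\pi(Y')}\ne Z$. The hypersurfaces $f'^n(Y')$ are distinct. Only finitely many hypersurfaces map into a given proper subvariety of $Z$, so $W$ is not preperiodic. Only finitely many hypersurfaces have an image of codimension at least two, so $W$ has codimension one.

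By \eqref{eq:heights}, $\hh_g(W)=0$. If $Z=\PP^1$, then $W$ is a preperiodic point, which is excluded. If $g$ is the power map, then $W$ is a boundary divisor or the closure of a torsion coset \cite{Zha95a}, so it is again preperiodic. Hence the factor is abelian, and $W$ is a torsion coset by \cite{Zha98}. This is ($\dagger2$).

\subsection{Proof of (2)$\Rightarrow$(1)}
Suppose that (2) holds and that $Y$ is not preperiodic. Spread out $X,f,L,Y$ over a smooth variety $S$ over $\Qbar$, so that the given data is the fiber at a $\Qbar$-generic point $s_0\in S(\C)$. Shrink $S$ so that the families are flat, with $X_s$ normal and $Y_s$ integral. We may assume $b=\dim S\ge1$. Let $s\in S(\Qbar)$.

\smallskip\noindent
\textbf{Step 1. We have $\hh(Y_s)=0$.}
Choose \'etale coordinates on $S$ centered at $s$, and let $\overline H$ be the pull-back of $\mathcal O_{\PP^b}(1)$ with its Weil metric. Let $\overline L$ be the invariant adelic line bundle of the family, which is nef \cite[Theorem 6.1.1]{YZ}. In the total space of $Y$, the preperiodic points over parameters whose coordinates are roots of unity are Zariski dense. They have height zero for $\overline L+\overline H$. The fundamental inequality \cite[Theorem 5.3.3]{YZ}, which bounds the normalized height by the essential minimum, gives $(\overline L+\overline H)^{k+b}=0$ on this total space. Hence $\overline L^k\cdot\overline H^b=0$. The $b$ coordinates are effective sections of $\overline H$ that cut out $s$. So $0\le\hh(Y_s)\le\overline L^k\cdot\overline H^b=0$.

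\smallskip\noindent
\textbf{Step 2. The hypersurface $Y_s$ is not preperiodic.}
Restrict the family to a smooth irreducible complex curve through $s$ and $s_0$. Over its function field, $Y$ has dense preperiodic points and is not preperiodic. At the place $s$, the canonical measures of $X$ and $Y$ are Dirac masses at the divisorial points $\eta_X$ and $\eta_Y$ of the special fibers. Equidistribution over function fields \cite{Fab,Gub} gives $f^n(\eta_Y)\to\eta_X$.

If $Y_s$ were preperiodic, some section $\sigma$ of a power of $L$, defined near the fiber $X_s$, would vanish on every $f_s^n(Y_s)$ but not on $X_s$. With $\varpi$ a uniformizer at $s$, we would get $\|\sigma\|(f^n(\eta_Y))\le|\varpi|<1=\|\sigma\|(\eta_X)$ for all $n$, a contradiction.

\smallskip\noindent
\textbf{Step 3. We let $s$ tend to $s_0$.}
By Proposition~\ref{prop:admissible}, each $X_s$ with $s\in S(\Qbar)$ carries an admissible family $\nu_s$. Identify balls of $X$ with balls of $X_s$ by local trivializations. As $s\to s_0$, the potentials of $T_s$ converge uniformly, and each inverse branch of $f^n$ is a limit of inverse branches of $f_s^n$. The constants $A$ and $c$ in the proof of Lemma~\ref{lem:plaques} are uniform for $s$ near $s_0$. So a subsequence of the $\nu_s$ converges to a family on $X$ that satisfies (A1) and, by lower semicontinuity, (A2). It satisfies (A3) with the $f^n(Y)$ replaced by the $f_s^n(Y_s)$, $s\to s_0$.

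By the argument of Step 1 in \S\ref{sec:31}, every cover of $X$, and every factor as in Theorem~\ref{thm:key}, is defined over a finite extension of $\Qbar(S)$. So they extend to all parameters near $s_0$. The modified condition (A3) therefore makes sense on covers. It is stable under restriction, conjugation and limits, and this stability is all that the proof of Theorem~\ref{thm:key} uses about (A3). We thus obtain a factor $\pi:X'\dashrightarrow Z$ as in that theorem.

If all the components of the $p^{-1}(f^n(Y))$ dominated $Z$, then \eqref{eq:kappa} would hold at all algebraic $s$ near $s_0$, with constants independent of $s$. Passing to the limit gives the same contradiction as before. So some component $Y'$ has $W=\overline{\pi(Y')}\ne Z$, and preperiodic points are dense in $W$. We conclude as in Step 3 of \S\ref{sec:31}, using the theorems of Laurent \cite{Lau} and Raynaud \cite{Ray}. This completes the proof of Theorem~\ref{thm:main}.

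\subsection{Proof of Theorem~\ref{thm:skew}}
We have seen that a preperiodic subvariety has dense preperiodic points, and height zero over $\Qbar$. Conversely, suppose that $Y$ has dense preperiodic points, or that $\hh(\overline Y)=0$. We argue by induction on $k$, the case $k=1$ being clear.

The first $k-1$ coordinates of $f$ form a regular skew product. The projection to $\C^{k-1}$ preserves preperiodicity and does not increase canonical heights. So the closure $Y_1$ of the projection of $Y$ is preperiodic by induction. Replacing $f$ by an iterate and $Y$ by an image, we may assume that $Y_1$ is invariant. Let $X$ be the closure of $Y_1\times\C$ in $\PP^k$. Then $f|_X$ is polarized. Either $\overline Y=X$, or $\overline Y$ is a hypersurface of $X$ that dominates $Y_1$.

Suppose that $Y$ is not preperiodic. Theorem~\ref{thm:main} gives $\pi:X'\dashrightarrow Z$ and $Y'$ as in ($\dagger2$). The hypersurface $Y'$ dominates $Y_1$ but not $Z$. So $\pi$ is nonconstant on the components of the general fiber of $X'\dashrightarrow Y_1$. Periodic points are dense in $Y_1$, so the same holds for some periodic fiber. This fiber has a periodic component. Its normalization has a self-map of degree greater than $1$ and a nonconstant map to $Z$, so it is an elliptic curve. It covers the line $\{x\}\times\C$ above a periodic point $x\in Y_1$, so the return map of that line is a Latt\`es map. But this return map is a polynomial, a contradiction. \qed

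\end{document}
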